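\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\p}{\partial}
\newcommand{\sect}[1]{\bigskip\bigskip\noindent{\bf\large #1}\par\medskip}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}

\begin{document}

\title{A Short Proof of Pinched Smooth Hyperbolization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\sect{Section 0. Introduction.}

Negative curvature is easy to arrange on singular spaces and hard to arrange on closed Riemannian manifolds. For a long time the smooth examples were the locally symmetric spaces of rank one and manifolds derived from them, by branching \cite{MS,GT,De} or by a change of smooth structure \cite{FJ}. On the singular side there is Gromov's hyperbolization \cite{G}, developed by Davis and Januszkiewicz \cite{DJ} and made strict by Charney and Davis \cite{CD}, which turns any triangulated manifold into a piecewise hyperbolic one. In 2011 Ontaneda \cite{O1,O2} showed that such spaces can be smoothed, with curvature as close to constant as one wishes. This paper gives a short, self-contained proof of his theorem.

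\head{Main Theorem (Ontaneda).} {\it For each closed smooth $n$-manifold $M$ and each $\epsilon>0$ one can find a closed Riemannian $n$-manifold $N$ and a smooth map $f:N\to M$ with the following properties.
\begin{enumerate}
\item[(i)] Every sectional curvature of $N$ lies in $[-1-\epsilon,-1]$.
\item[(ii)] For every abelian group $R$, the map $f_*:H_*(N;R)\to H_*(M;R)$ is onto.
\item[(iii)] Over any ring for which $M$ is orientable, $N$ is orientable and $f$ has degree one. The map $f^*:H^*(M;R)\to H^*(N;R)$ is injective for every $R$.
\item[(iv)] The Pontryagin classes satisfy $f^*p_i(M)=p_i(N)$ in rational cohomology.
\end{enumerate}}

\head{Addendum to Main Theorem.} {\it One can take $N$ homeomorphic to the Charney--Davis hyperbolization $K_X$ of a smooth cubification $K$ of $M$, formed with a piece $X$ whose faces have normal neighborhoods as wide as we please.}

\medskip
The only earlier proof we know is Ontaneda's, which in its final form \cite{O2} rests on six companion papers. Later refinements, such as that of Bustamante, Reyes and Riolo \cite{BRR}, take it as an input. That proof has two long parts. The metric part involves charts close to hyperbolic, warp forcing, cut limits and sets of widths. The topological part produces ``normal'' smooth structures by means of Kirby--Siebenmann theory and the $h$-cobordism theorem, with a separate argument in dimension four.

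None of this is needed below, and no result of \cite{O1,O2,CD} is assumed. Beyond textbook geometry and topology, we quote only the existence of smooth triangulations and a few classical facts on orthogonal groups, stated in Section 4 and Appendix B. We do not treat the results of \cite{O1} on cusps. The next three items explain the idea informally.

\head{0.1. Dimension two.} Take a Euclidean cone $h=d\rho^2+\alpha^2\rho^2d\vartheta^2$. Putting $\rho=\sinh r$ gives
$$h-\big(d\sqrt{1+\rho^2}\,\big)^2=dr^2+\alpha^2\sinh^2r\,d\vartheta^2 .$$
So the hyperbolic cone is a spacelike graph over the Euclidean one. We smooth the Euclidean cone by letting $\alpha$ move slowly to $1$ as $\log\rho\to-\infty$. This may create enormous curvature near the tip, but a dilation makes that curvature small and does not affect the slowness. The graph over the dilated cone is the smoothing of Gromov and Thurston \cite{GT}.

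\head{0.2. Higher dimensions.} In dimension three one smooths along the edges and then at the vertices. In hyperbolic terms the two steps interfere. The first yields a metric warped about an edge and not about the vertex, and the second needs an amount of room that depends on the first.

In Euclidean terms the interference disappears. Extending a smoothing along an edge means taking a Riemannian product with a line. Slowness is a bound on two Lie derivatives along the radial field, and products preserve it exactly. Room is never lacking, since $\log\rho$ is unbounded below. So the whole induction can be run with no attention to curvature. At the end we dilate once and apply the Gauss equation once.

\head{0.3. The smooth structure.} We never change the smooth structure of $M$. Mollifying the coordinates of a cubification gives smooth hypersurfaces with normal crossings, and an explicit flow shows that the cells they cut out are standard discs. The manifold $N$ is a component of a regular level set in $M\times A$, where $A$ is a closed hyperbolic manifold of larger dimension. Its metric is the restriction of a single tensor
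$$\kappa-d\tau^2+\tau^2\sigma_A ,$$
where $\sigma_A$ is the metric of $A$, and the tensor $\kappa$ and function $\tau$ live on $M$.

\head{0.4. Sources.} The plan of smoothing transversally to the strata, in order of increasing codimension and inside a large piece, is Ontaneda's. So is the use of deep congruence subgroups to get large pieces. The model space of 1.2 is his hyperbolic extension in other coordinates, and Lemma 3.1 is a scale-free form of his forcing constructions, which descend from \cite{GT,FJ}. Hyperbolizing by a fiber product goes back to Williams \cite{W}, and the regular value argument for its tangent bundle is from \cite{DJ,CD}. The arithmetic manifolds of Section 4 are those of \cite{CD}, and the fact in Appendix B is due to Millson and Raghunathan \cite{MR}. Spacelike graphs have been used to smooth cone points on surfaces, for instance in \cite{La}. Li, Ma and Zheng \cite{LMZ} also smooth piecewise smooth coordinates to present a hyperbolized manifold as a regular level. What we believe to be new is the dilation invariant reduction of Sections 1 and 3, its combination with the cells of Section 2, and the formula for the metric.

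\medskip
Section 1 contains the curvature estimate. Section 2 cuts $M$ into cells, and Section 3 puts compatible cone structures on them. Section 4 supplies $A$. The Main Theorem is proved in Section 5 and the Addendum in Section 6. Two standard facts are proved in the appendices.

\sect{Section 1. Cone Structures and Their Curvature.}

Norms are operator norms. We identify symmetric 2-tensors with symmetric endomorphisms.

\head{1.1. Cone structures.} Let $(D,h)$ be a Riemannian manifold and $Q$ a smooth function on $D$. Put $\xi=\frac12\nabla Q$, and suppose that $|\xi|^2=Q$. The basic example is $\R^l$ with $Q=|w|^2$, for which $\xi$ is the Euler field. Write
$$S=\nabla\xi-\mathrm{Id},\qquad \cL=L_\xi-2,$$
where $L_\xi$ is the Lie derivative on covariant 2-tensors. The tensor $S$ is symmetric, and differentiating $|\xi|^2=Q$ gives $\nabla_\xi\xi=\xi$. Since $L_\xi T=\nabla_\xi T+T\,\nabla\xi+\nabla\xi\,T$ for symmetric $T$, we have
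\begin{equation}
S\xi=0,\qquad \cL h=2S,\qquad \cL^2h=2\nabla_\xi S+4S^2. \tag{1.1.1}
\end{equation}

We call $(h,Q)$ an {\it $\eta$-cone structure} if $|\cL h|\le\eta$ and $|\cL^2h|\le\eta$ everywhere. It is {\it $\eta$-flat at $z$} if, at $z$, we have $|\nabla S|\le\eta$ and the sectional curvatures of $h$ lie in $[-\eta,\eta]$. Three properties follow directly from these definitions.

\head{A. Products.} Both conditions pass from $(h,Q)$ to $(h+|dt|^2,\,Q+|t|^2)$ on $D\times\R^l$. Indeed $S$, $\cL h$, $\cL^2h$ and the curvature tensor of the product are pulled back from $D$.

\head{B. Dilations.} Replacing $(h,Q)$ by $(\lambda^2h,\lambda^2Q)$ does not change $\xi$, $|\cL h|$ or $|\cL^2h|$. It divides $|\nabla S|$ by $\lambda$ and the curvatures by $\lambda^2$. Thus an $\eta$-cone structure becomes $\eta$-flat on any given compact set after a large enough dilation.

\head{C. Polar form.} Write $\R^k-\{0\}=S^{k-1}\times\R$, with $r=\log|w|$, and let $Q=|w|^2$. Then $\xi$ is the Euler field $\p_r$ exactly when $h=e^{2r}(dr^2+G_r)$ for a family $G_r$ of metrics on $S^{k-1}$. In that case $|\xi|^2=Q$ and $\cL^ih=e^{2r}\p_r^iG_r$ for $i=1,2$. So we have an $\eta$-cone structure exactly when $\p_rG_r$ and $\p_r^2G_r$ have $G_r$-norm at most $\eta$.

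\head{1.2. The hyperboloid over a cone structure.} Let $\R^{l,1}$ be Minkowski space, with form $\langle\ ,\ \rangle$ and time coordinate $w_0$. Define
$$\widehat D^{\,l}=\{(z,w)\in D\times\R^{l,1}:\ Q(z)+\langle w,w\rangle=-1,\ w_0>0\},$$
and let $g$ be the restriction of $h+\langle dw,dw\rangle$ to this hypersurface.

\head{Proposition 1.2.1.} {\it The tensor $g$ is a Riemannian metric. If $(h,Q)$ is an $\eta$-cone structure that is $\eta$-flat at $z$, with $\eta\le1$, then the sectional curvatures of $g$ at $(z,w)$ are within $6\eta$ of $-1$.}

\head{Proof.} By A we may absorb the space coordinates of $w$ into $D$, and so assume $l=0$. The hypersurface is then the graph of $u=\sqrt{1+Q}$, and $g=h-du^2$. Note that $du=h(\xi,\cdot)/u$. For a vector $Y$ put $a=h(Y,\xi)/u^2$ and $Y_0=Y-a\xi$. Using $|\xi|^2=u^2-1$ we find
\begin{equation}
|Y_0|^2+a^2=|Y|^2-a^2u^2=g(Y,Y). \tag{1.2.2}
\end{equation}
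Hence $g$ is positive definite.

The graph has timelike unit normal $\xi+u\,\p/\p w_0$. Differentiating it shows that the second fundamental form is $h+S-du^2=g+S$. Let $X,Y$ be a $g$-orthonormal basis of a plane $\Pi$, chosen so that $h(X,\xi)=0$. Then $|X|=1$, and the Gauss equation reads
$$\sec_g(\Pi)=h\big(R^h(X,Y)Y,X\big)-\det\big((g+S)|_\Pi\big).$$
Because $S\xi=0$, (1.2.2) shows that $S$ has $g$-norm at most $\eta/2$. So the determinant is within $\eta+\eta^2/4\le5\eta/4$ of $1$.

Substituting $Y=Y_0+a\xi$, the first term becomes
$$h\big(R^h(X,Y_0)Y_0,X\big)+2a\,h\big(R^h(X,Y_0)\xi,X\big)+a^2h\big(R^h(X,\xi)\xi,X\big),$$
with $|Y_0|^2+a^2=1$. The first summand is at most $\eta$ in absolute value. The identity $R^h(V,W)\xi=(\nabla_VS)W-(\nabla_WS)V$ bounds the second by $4|a||Y_0|\eta\le2\eta$. The same identity and (1.1.1) give
$$R^h(X,\xi)\xi=-S(X+SX)-(\nabla_\xi S)X=\big(-S+S^2-\tfrac12\cL^2h\big)X,$$
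which bounds the third by $5\eta/4$. The four errors add up to less than $6\eta$. \qed

\sect{Section 2. Smooth Cubifications and Their Dual Cells.}

We may treat the components of $M$ separately, and for $n\le1$ we may take $N=M$. So from now on $M$ is connected and $n\ge2$.

\head{2.1. The cubification.} Choose a smooth triangulation of $M$ \cite{Mu}, with vertices $1,\dots,m$. The points $x\in[0,1]^m$ such that $\max x_i=1$ and $\{i:x_i>0\}$ spans a simplex form a subcomplex $K$ of the cube. The map $x\mapsto x/\sum x_i$ gives a homeomorphism $K\to M$ that is a smooth embedding on each face. This is the cubification used in \cite[Appendix G]{O1}.

Rescale the cube to $\square^m=[-1,1]^m$ and identify $M$ with $K$. The coordinates $x_i$ become functions on $M$. They are continuous, and smooth on each face, hence Lipschitz.

For $c\in\{-1,0,1\}^m$ write $I(c)=\{i:c_i=0\}$ and $J(c)=\{j:c_j\ne0\}$, or simply $I$ and $J$. Consider the open set
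$$U_c=\{z\in M:\ |x_i|<1\ \ (i\in I),\quad c_jx_j>-1\ \ (j\in J)\}.$$
Every face of $K$ that meets $U_c$ contains the point $c$. In particular $U_c$ is empty unless $c\in K$. We use two kinds of vector fields:
$$Z_j=\p/\p x_j\ \ \text{on }\{|x_j|<1\},\qquad\quad E_c=x-c\ \ \text{on }U_c .$$
Each is tangent to every face of $K$ that meets its domain, so each defines a {\it continuous} vector field on an open subset of $M$. Almost everywhere, $Z_jx_i=\delta_{ij}$ and $E_cx_i=x_i-c_i$. If $\chi$ is a smooth chart of $M$ with $\chi(c)=0$, Taylor's formula on each face through $c$ gives
\begin{equation}
E_c\,\chi=\chi+O(|\chi|^2). \tag{2.1.1}
\end{equation}

\head{2.2. Smoothing the coordinates.} Convolve $x_i$ at scale $\delta$ in the charts of a fixed finite atlas, and patch the results with a fixed partition of unity. Call the resulting smooth function $y_i$. We write $o(1)$ for a quantity that tends to $0$ uniformly as $\delta\to0$. Then $y_i=x_i+o(1)$, and $|dy_i|$ is bounded independently of $\delta$.

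Suppose $V$ is a continuous vector field and $Vx_i$ agrees almost everywhere with a continuous function $F$. Then $Vy_i=F+o(1)$ on compact sets. Indeed, in a chart, the derivative of the convolution along $V(z)$ is an average of $dx_i|_{z'}(V(z))$ over points $z'$ near $z$, and this differs from $F(z')$ by $O(|V(z)-V(z')|)$. The derivatives of the partition of unity sum to zero, so they contribute $o(1)$. Therefore
\begin{equation}
\begin{array}{ll}
Z_jy_i=\delta_{ij}+o(1)&\text{on }\{|x_j|\le\frac12\},\\[2pt]
E_cy_i=x_i-c_i+o(1)&\text{on compact subsets of }U_c .
\end{array}\tag{2.2.1}
\end{equation}
For small $\delta$ it follows that, at each point, the $dy_i$ with $|y_i|\le\frac14$ are linearly independent. So the hypersurfaces $H_i=\{y_i=0\}$ have normal crossings. They divide $M$ into the {\it cells}
$$D_c=\{z\in M:\ y_i=0\ \ (i\in I),\quad c_jy_j>0\ \ (j\in J)\}.$$
For small $\delta$ the cell $D_c$ lies in a fixed compact subset of $U_c$, and so is empty unless $c\in K$. It is a submanifold of dimension $k=n-|I|$.

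\head{Lemma 2.2.2.} {\it Let $\delta$ be small and $c\in K$. Then $D_c$ contains a smoothly embedded closed $k$-ball $B$, and carries a smooth vector field $\zeta$, such that:
\begin{enumerate}
\item[(a)] for $j\in J$ we have $|y_j|>\frac14$ on $B$, and $\zeta|y_j|\le-\frac12$ wherever $|y_j|\le\frac14$;
\item[(b)] $\zeta$ points strictly out of $B$ along $\p B$;
\item[(c)] every backward trajectory of $\zeta$ enters the interior of $B$.
\end{enumerate}}

\head{Proof.} For $i\in I$ we have $x_i=o(1)$ on $D_c$, hence $E_cy_i=o(1)$ there. By (2.2.1), adding to $E_c$ a combination of the $Z_i$, $i\in I$, with coefficients $o(1)$ makes it tangent to $D_c$. Approximating uniformly, we get a smooth field $\zeta=E_c+o(1)$ on $D_c$. By (2.2.1) again,
$$\zeta|y_j|=|y_j|-1+o(1)\qquad(j\in J).$$
This gives the second half of (a). It also shows that a backward trajectory stays in a compact subset of $D_c$ and eventually has $|y_j|=1+o(1)$ for all $j\in J$. Thus every backward trajectory ends up within $o(1)$ of the point $c$.

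To construct $B$, choose a chart $(v,w)\in\R^I\times\R^k$ centered at $c$, with $\p/\p v_i=Z_i$ at $c$. Let $\Lambda$ be a Lipschitz constant for $x_I=(x_i)_{i\in I}$ in this chart. Fix $\rho>0$, independent of $\delta$, so small that the following hold on the box $P=\{|v|\le3\Lambda\rho,\ |w|\le\rho\}$:
\begin{itemize}
\item $c_jx_j>\frac12$ for $j\in J$;
\item $|\p y_I/\p v-\mathrm{Id}|\le\frac12$ for all small $\delta$;
\item $E_c|w|^2\ge\rho^2$ where $|w|=\rho$.
\end{itemize}
The second is possible by (2.2.1), the continuity of the $Z_i$ and the bound on $dy_i$. The third is possible by (2.1.1).

We have $|y_I(0,w)|\le\Lambda\rho+o(1)$. So for each $w$ the map $v\mapsto v-y_I(v,w)$ is a contraction of the ball $|v|\le3\Lambda\rho$ into its interior. Hence $B=D_c\cap P$ is the graph of a smooth function over the ball $|w|\le\rho$. For small $\delta$ the first condition completes (a) and the third gives (b). Finally (c) holds because $P$ is a neighborhood of $c$ that does not depend on $\delta$. \qed

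\medskip
We now fix a small $\delta$. How small depends only on the cubification.

\head{2.3. Collars.} The following standard fact is proved in Appendix A.

\head{Lemma 2.3.1.} {\it There are $b\in(0,\frac14)$ and smooth vector fields $\p_i$ on the slabs $\{|y_i|<b\}$ such that $\p_iy_j=\delta_{ij}$ and $[\p_i,\p_j]=0$ wherever $|y_i|<b$ and $|y_j|<b$.}

\medskip
The lemma stays true when $b$ is decreased. Let $\pi_i:\{|y_i|<b\}\to H_i$ be the projection along $\p_i$. These projections commute, and we write $\pi_I$ for the composite of those with $i\in I$. For $l\neq i$, the map $\pi_i$ preserves $y_l$ where $|y_l|<b$, and it preserves the sets $\{y_l\ge b\}$ and $\{y_l\le-b\}$.

For $j\in J(c)$, let $c/j$ denote $c$ with its $j$th entry replaced by $0$. Then $(\pi_j,|y_j|)$ is a diffeomorphism
$$D_c\cap\{|y_j|<b\}\ \longrightarrow\ D_{c/j}\times(0,b).$$

\sect{Section 3. Smoothing Cones.}

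We first fill in a single cone.

\head{Lemma 3.1.} {\it Let $(h,|w|^2)$ be an $\eta$-cone structure outside a ball in $\R^k$, with $\xi$ the Euler field. Then some metric $h'$ on $\R^k$ agrees with $h$ outside a compact set and makes $(h',|w|^2)$ a $2\eta$-cone structure.}

\head{Proof.} By C of 1.1, $h=e^{2r}(dr^2+G_r)$ for $r\ge r_0$. Choose a smooth $\mu:\R\to[r_0,\infty)$ that is constant for $r\le r_0$, equals $r$ for $r\ge r_0+2$, and has $|\mu'|,|\mu''|\le1$. By the chain rule, the first two derivatives of $G_{\mu(r)}$ have norm at most $2\eta$. For $r\le r_0$ this family is a fixed metric $G$.

Let $G^\circ$ be the round metric, and let $\beta:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For $r\le r_0$ replace $G$ by
$$G+\beta\big((r_0-r)/d\big)\,(G^\circ-G).$$
The first two derivatives of this family are $O(1/d)$, so they have norm at most $2\eta$ for large $d$. The resulting metric $h'$ is Euclidean near the origin. \qed

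\head{Proposition 3.2.} {\it Given $\eta>0$, there are $\lambda>0$, a number $b$ as in Lemma 2.3.1, and $\eta$-cone structures $(h_c,Q_c)$ on the cells $D_c$, with the following two properties. First, for $j\in J(c)$ and $t_j=\lambda/|y_j|$,
\begin{equation}
h_c=\pi_j^*h_{c/j}+dt_j^2,\qquad Q_c=Q_{c/j}\circ\pi_j+t_j^2\qquad\text{on }D_c\cap\{|y_j|<b\}. \tag{3.2.1}
\end{equation}
Second, $(h_c,Q_c)$ is $\eta$-flat at all points where $|y_j|\ge b/2$ for every $j\in J(c)$.}

\head{Proof.} It suffices to obtain the first property with $\lambda=1$. The second concerns finitely many compact sets, so it then follows on dilating all the structures by one large $\lambda$ (B of 1.1).

We construct $2^{k-n}\eta$-cone structures on the $k$-dimensional cells by induction on $k$, decreasing $b$ at each step. A cell of dimension $0$ is a point, and there $Q=0$. Let $D=D_c$ have dimension $k\ge1$, and put $\ell=\min_{j\in J}|y_j|$. The sets $\{\ell\ge\mathrm{const}>0\}$ are compact in $D$.

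\medskip\noindent{\it Step 1. The structure near infinity.} Use (3.2.1) to define $(h,Q)$ on $\{\ell<b\}$. Where $|y_j|,|y_l|<b$, the definitions from $j$ and from $l$ agree: by induction, both give the product of the structure on $D_{c/j/l}$ with the Euclidean $(t_j,t_l)$-plane. By A of 1.1 we get a $2^{k-1-n}\eta$-cone structure. It satisfies
$$Q\ge\ell^{-2},\qquad \xi Q=2Q,\qquad \xi|y_j|=-|y_j|\ \text{ where }|y_j|<b .$$
Choose $\rho$ with $Q<\rho^2$ on the compact set $\{\ell=b/2\}$, and let
$$W=D-\{\ell<b/2,\ Q>\rho^2\}.$$
Then $W$ is a compact manifold with boundary, $Q=\rho^2$ on $\p W$, and the flow of $\xi$ identifies $D-\mathrm{int}\,W$ with $\p W\times[0,\infty)$.

\medskip\noindent{\it Step 2. $W$ is a standard ball.} Take $B\subset\mathrm{int}\,W$ and $\zeta$ from Lemma 2.2.2. Let $\zeta'$ be a pointwise convex combination of $\xi$ and $\zeta$, equal to $\xi$ on $\{\ell\le b/2\}$ and to $\zeta$ on $\{\ell\ge b\}$. By (a), $\zeta'|y_j|\le-|y_j|$ wherever $|y_j|<b$. Hence each backward trajectory of $\zeta'$ reaches $\{\ell\ge b\}$ and stays there. By (c) it then enters $\mathrm{int}\,B$.

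On the compact manifold $W-\mathrm{int}\,B$, the field $\zeta'$ points in along $\p B$ and out along $\p W$. No forward trajectory stays in this manifold forever, since its limit set would be a nonempty invariant set missing $\mathrm{int}\,B$. So the flow identifies $W-\mathrm{int}\,B$ with $\p B\times[0,1]$, and $W$ is diffeomorphic to a closed $k$-ball.

\medskip\noindent{\it Step 3. Filling in.} Choose a diffeomorphism from $W$ to $\{|w|\le\rho\}\subset\R^k$. By uniqueness of collars we may assume that it carries $\xi$ to the Euler field near $\p W$. Extend it along the two flows to a diffeomorphism $D\to\R^k$. Outside $W$ we then have $Q=|w|^2$, because $\xi Q=2Q$. Lemma 3.1 gives a $2^{k-n}\eta$-cone structure on $D$ that equals $(h,Q)$ outside a compact set. It satisfies (3.2.1) for a smaller $b$. \qed

\sect{Section 4. Large Charney--Davis Manifolds.}

Let $\omega=(1+\sqrt5)/2$, a unit of $\cO=\Z[\omega]$. Give $\R^{m+1}$, with basis $e_0,\dots,e_m$, the form
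$$\langle a,a\rangle=-\omega a_0^2+a_1^2+\dots+a_m^2 .$$
Let $\HH^m$ be the upper sheet of $\{\langle a,a\rangle=-1\}$. The Galois conjugate of this form is positive definite. It follows that the group $SO(\cO)$ of isometries with entries in $\cO$ and determinant $1$ is a cocompact lattice in $SO(m,1)$ \cite{Bo}. For an integer $q\ge3$, the subgroup $\Gamma$ of matrices congruent to the identity modulo $q$ is torsion free, by Minkowski's lemma. If $q$ is sufficiently divisible then $\Gamma$ also preserves $\HH^m$ (Appendix B). For such $q$,
$$A=\HH^m/\Gamma$$
is a closed orientable hyperbolic manifold. We denote its metric by $\sigma_A$.

\head{Lemma 4.1.} {\it Let $L>0$ and $q^2>4+4L^2$. Suppose $\nu\in\Gamma e_i$ and $\nu'\in\Gamma e_j$, with $i,j\ge1$, and suppose $|\langle a,\nu\rangle|<L$ and $|\langle a,\nu'\rangle|<L$ for some $a\in\HH^m$. Then $\nu=\nu'$ if $i=j$, and $\langle\nu,\nu'\rangle=0$ if $i\ne j$.}

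\head{Proof.} Put $\alpha=\langle\nu,\nu'\rangle-\delta_{ij}\in q\cO$. Splitting $\nu$ and $\nu'$ along $a$ and $a^\perp$ gives $|\langle\nu,\nu'\rangle|\le1+2L^2$, so $|\alpha|\le2+2L^2$. The conjugates of $\nu$ and $\nu'$ are unit vectors of a definite form, so $|\bar\alpha|\le2$. Thus $|\alpha\bar\alpha|<q^2$, which forces $\alpha=0$. If $i=j$, the conjugate unit vectors have inner product $1$, and so they coincide. \qed

\medskip
Let $V_j\subset A$ be the image of the slab $\{|\langle a,e_j\rangle|<L\}$. By the lemma there is a well defined smooth function
$$s_j:V_j\to(-L,L),\qquad s_j(a)=\langle a,\nu\rangle,$$
where $\nu\in\Gamma e_j$ is the vector whose slab contains the chosen lift of $a$. Since these slabs are disjoint, the sets $\{|s_j|\le L'\}$ with $L'<L$ are closed in $A$. So the $Y_j=\{s_j=0\}$ are closed, two-sided, totally geodesic hypersurfaces. They meet orthogonally.

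\head{Lemma 4.2.} {\it The intersection $Y_1\cap\dots\cap Y_m$ is a single point $o$.}

\head{Proof.} Let $o$ be the image of $e_0/\sqrt\omega$. Any point of the intersection lifts to a vector orthogonal to some $\nu_j\in\Gamma e_j$, $j=1,\dots,m$. These are orthonormal by Lemma 4.1. Let $\gamma$ be the real isometry of determinant $1$ with $\gamma e_j=\nu_j$ for $j\geq1$.

If $F$ is the diagonal matrix of the form, then $\gamma=F^{-1}\,\mathrm{cof}(\gamma)\,F$, where $\mathrm{cof}$ is the cofactor matrix. Column $0$ of $\mathrm{cof}(\gamma)$ consists of signed minors of $(\nu_1,\dots,\nu_m)$, so it lies in $\cO^{m+1}$ and is congruent to $e_0$ modulo $q$. As $F$ is invertible over $\cO$, the same is true of $\gamma e_0$. Hence $\gamma\in\Gamma$, and our lift is $\gamma e_0/\sqrt\omega$. \qed

\sect{Section 5. Proof of the Main Theorem.}

Choose $\eta\in(0,\frac16)$ with $(1+6\eta)/(1-6\eta)\le1+\epsilon$. Take $\lambda$, $b$ and $(h_c,Q_c)$ from Proposition 3.2. Then take $A$ as in Section 4, for some $L\ge8\lambda/b$.

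\head{5.1. The tensor $\kappa$ and the function $\tau$.} Let $\beta$ be an even smooth function, equal to $1$ on $[-b/2,b/2]$, positive exactly on $(-b,b)$, and nonincreasing in $|y|$. Put $\theta(y)=\lambda\beta(y)/y$ and $\theta_j=\theta(y_j)$. On $D_c$ define
\begin{equation}
\kappa_c=h_c-\sum_{j\in J}d\theta_j^2,\qquad \tau_c=\Big(1+Q_c-\sum_{j\in J}\theta_j^2\Big)^{1/2}. \tag{5.1.1}
\end{equation}
Repeated use of (3.2.1) shows that $Q_c$ is at least the sum of the $t_j^2$ over those $j\in J$ with $|y_j|<b$. Hence $\tau_c\ge1$.

Where $|y_j|<b/2$ we have $\theta_j=\pm t_j$, so (3.2.1) gives $\kappa_c=\pi_j^*\kappa_{c/j}$ and $\tau_c=\tau_{c/j}\circ\pi_j$ there. Now cover $M$ by the open sets
$$O_c=\{|y_i|<b/2\ \ (i\in I),\quad c_jy_j>0\ \ (j\in J)\},$$
and pull back $(\kappa_c,\tau_c)$ by $\pi_I:O_c\to D_c$. On $O_c\cap O_{c'}$ both pullbacks equal the pullback by $\pi_{I(c)\cup I(c')}$ from the corresponding cell. We therefore obtain a smooth symmetric tensor $\kappa$ and a smooth function $\tau\ge1$ on all of $M$.

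\head{5.2. The manifold.} Let $\phi:\R\to[-\frac12,\frac12]$ be smooth and odd, with $\phi'>0$ on $(-L/2,L/2)$ and $\phi=\frac12$ on $[L/2,\infty)$. For $|y|\ge b/3$ we have $|\theta(y)|\le3\lambda/b<L/2$. So there is a smooth $\psi:\R\to[0,1]$ with
$$\psi=1+\phi\circ\theta\ \text{ for }y\le-b/3,\qquad \psi=\phi\circ\theta\ \text{ for }y\ge b/3,$$
and with $\psi'<0$ on $(-b,b)$. Define $\Phi:M\times A\to(\R/\Z)^m$ by
$$\Phi_j(z,a)=\psi\big(y_j(z)\big)-\phi\big(\tau(z)\,s_j(a)\big),$$
where the second term is read as $\frac12$ when $a\notin V_j$. This map is smooth because $\tau\ge1$. Let $N'=\Phi^{-1}(0)$, a compact set. By the choice of $\psi$,
\begin{equation}
\text{if }|y_j(z)|>b/3,\text{ then }\ \Phi_j(z,a)=0\iff a\in V_j\text{ and }\tau(z)s_j(a)=\theta_j(z). \tag{5.2.1}
\end{equation}

\head{Proposition 5.2.2.} {\it Zero is a regular value of $\Phi$. The tensor
$$g=\kappa-d\tau^2+\tau^2\sigma_A$$
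restricts to a Riemannian metric on the $n$-manifold $N'$, with sectional curvatures within $6\eta$ of $-1$.}

\head{Proof.} Fix a point $(z_*,a_*)\in N'$. Put $c_i=0$ if $|y_i(z_*)|<b/2$, and $c_i=\mathrm{sign}\,y_i(z_*)$ otherwise. Then $z_*\in O_c$. Near $z_*$ we use the coordinates $y_I$ and $\bar z=\pi_I(z)\in D_c$. The tensor $\kappa$ and the functions $\tau$ and $\theta_j$, $j\in J$, are pulled back from $D_c$. The structure $(h_c,Q_c)$ is $\eta$-flat at $\bar z_*$.

By (5.2.1), $a_*\in V_j$ for all $j\in J$. Lift a neighborhood of $a_*$ to $\HH^m$. There $s_j=\langle a,\nu_j\rangle$ for $j\in J$, and the $\nu_j$ are orthonormal by Lemma 4.1. Their orthogonal complement $\Omega$ is a copy of $\R^{|I|,1}$. As coordinates for $a$ we use $s_J$ and the nearest point $\bar a\in\HH^m\cap\Omega$.

The matrix $\p\Phi/\p(y_I,s_J)$ is triangular. Its diagonal entries are $\psi'(y_i)$ and $-\tau\phi'(\tau s_j)$, which are nonzero at our point. So $\Phi$ is a submersion there, and $(\bar z,\bar a)$ are local coordinates on $N'$.

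On $N'$, (5.2.1) gives
$$\tau a=\sum_{j\in J}\theta_j\nu_j+w,\qquad w\in\Omega,$$
with $w$ a positive multiple of $\bar a$. Taking norms and using (5.1.1),
$$\langle w,w\rangle=-\tau^2-\sum_{j\in J}\theta_j^2=-1-Q_c(\bar z).$$
Thus $(\bar z,w)$ is a local diffeomorphism from $N'$ to the hyperboloid $\widehat D_c^{\,|I|}$ of 1.2. Differentiating $\tau a$ and taking norms gives
$$-d\tau^2+\tau^2\sigma_A=\sum_{j\in J}d\theta_j^2+\langle dw,dw\rangle .$$
Adding $\kappa$, we get $g=h_c+\langle dw,dw\rangle$. So this local diffeomorphism is an isometry, and Proposition 1.2.1 applies. \qed

\head{5.3. Conclusion.} Let $z_0$ be a vertex of $K$. Near $z_0$ all $|y_j|$ exceed $b$, so all $\theta_j$ vanish. By (5.2.1) and Lemma 4.2, the part of $N'$ over a small connected neighborhood $U$ of $z_0$ is exactly $U\times\{o\}$. Let $N$ be the component of $N'$ that contains it, and let $f:N\to M$ be the projection. With the metric $(1-6\eta)g$, the manifold $N$ satisfies (i).

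The map $\Phi$ trivializes the normal bundle of $N$, so
$$TN\oplus\R^m\cong(TM\oplus TA)|_N .$$
The bundle $TA$ is orientable. Its rational Pontryagin classes vanish by Chern--Weil theory, since $TA\oplus\R$ is the flat bundle with fiber $\R^{m,1}$. This proves (iv). It also shows that the orientation system $\Z_M$ of $M$ pulls back to that of $N$, which gives the first assertion of (iii).

Since $f$ is a diffeomorphism over $U$, the twisted fundamental classes can be chosen so that $f_*[N]=[M]$. In particular $f$ has degree one in the orientable case. For a cohomology class $\alpha$ of $M$, with coefficients in $R$ or in $R\otimes\Z_M$, we get
$$f_*\big(f^*\alpha\cap[N]\big)=\alpha\cap[M].$$
By Poincar\'e duality, capping with $[M]$ is an isomorphism in both cases. Coefficients $R\otimes\Z_M$ give (ii), and coefficients $R$ give the injectivity of $f^*$. The Main Theorem follows. \qed

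\sect{Section 6. Proof of the Addendum.}

We recall the terminology of \cite{CD}. Let $B_n$ be the symmetry group of $\square^n$. A {\it hyperbolization piece} is a compact connected orientable hyperbolic $n$-manifold $X$ with right-angled corners and an isometric $B_n$-action. It comes with an equivariant degree one map to $\square^n$. The preimages of the faces of $\square^n$ are the faces of $X$. They are totally geodesic and need not be connected, except that each vertex is one point. The space $K_X$ is made by replacing each $n$-cube of $K$ by a copy of $X$, and gluing faces by the symmetries that glue the cubes.

\head{6.1. The piece.} Cut $A$ along the $Y_j$ to obtain a manifold with corners $\bar A$. Define $\bar\phi:\bar A\to\square^m$ by letting $\bar\phi_j=\pm1-2\phi(s_j)$ on the side $\pm s_j\ge0$ of $V_j$, and $\bar\phi_j=0$ elsewhere. For a face $F$ of $\square^m$ put $\bar A_F=\bar\phi^{-1}(F)$. The signed permutations of $e_1,\dots,e_m$ normalize $\Gamma$. So $B_m$ acts on $\bar A$ by isometries, and $\bar\phi$ is equivariant.

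\head{Lemma 6.1.1.} {\it An element of $B_m$ that fixes a face $F$ pointwise also fixes $\bar A_F$ pointwise.}

\head{Proof.} Let $c$ be the center of $F$. The pointwise stabilizer of $F$ is generated by the reflections $r$ in the vectors $c_je_j-c_le_l$, for distinct $j,l\in J(c)$. A point of $\bar A_F$ lifts to a point $a\in\HH^m$, together with a choice of side of each wall through $a$. These walls include $\nu_j^\perp$ and $\nu_l^\perp$ for some $\nu_j\in\Gamma e_j$ and $\nu_l\in\Gamma e_l$.

The vector $c_j\nu_j-c_l\nu_l$ has square norm $2$. So the reflection $r'$ in it has entries in $\cO$, and $r'\equiv r$ modulo $q$. Hence $r'$ and $r$ induce the same isometry of $A$. But $r'$ fixes $a$ and preserves the chosen orthant at $a$. \qed

\medskip
Each vertex of $\bar A$ is a single point, by Lemma 4.2. The closed geodesic through $o$ in $\bigcap_{j\ne i}Y_j$ meets $Y_i$ only at $o$. It therefore cuts open to an arc joining the two vertices of any edge in direction $i$. Consequently all the vertices of $\bar A_F$ lie in one component $X_F$.

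For $\dim F=n$, the manifolds $X_F$ are copies of one hyperbolization piece $X$. Here $B_n$ acts by Lemma 6.1.1, and the degree is one because $\bar\phi$ is a diffeomorphism over a neighborhood of a vertex. By Lemma 4.1 the faces of $X$ have normal neighborhoods of width $\sinh^{-1}L$, and $L$ is as large as we like.

If $F$ and $F'$ are $n$-faces of $K$ that meet, some element of $B_m$ takes $F$ to $F'$ and fixes $F\cap F'$ pointwise. By Lemma 6.1.1, $X_F$ and $X_{F'}$ have the same part over $F\cap F'$, and they are glued along it as in the definition of $K_X$. So $K_X$ is the component of $\bar\phi^{-1}(K)$ that contains the vertices.

\head{6.2. The homeomorphism.} It remains to find a homeomorphism $N'\to\bar\phi^{-1}(K)$ that takes $(z_0,o)$ to a vertex. We do this in three steps.

First, replace $\tau$ in the definition of $\Phi$ by $1+t(\tau-1)$, for $t\in[0,1]$. The proof that $0$ is a regular value works for each $t$. So by Ehresmann's theorem we may assume $\tau=1$. Put $\bar\psi=1-2\psi$, which equals $\pm1$ for $\pm y\ge b$, and apply it coordinatewise. Then $N'$ is identified with
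$$\{(z,a)\in K\times\bar A:\ \bar\psi(y(z))=\bar\phi(a)\}.$$

Second, we replace $y$ by $x$. Fix a smooth $\beta:\R\to[0,1]$, supported in $(-\frac12,\frac12)$ and equal to $1$ on $[-\frac13,\frac13]$. Define $\Theta:K\to K$ by
$$x_j\circ\Theta=x_j+\beta(x_j)(y_j-x_j).$$
Provided $\delta$ was chosen small, $\Theta$ maps each open face properly to itself, and its Jacobian there is block triangular. The rows with $|x_j|\ge\frac12$ are those of the identity, and the remaining diagonal block is $\mathrm{Id}+o(1)$ by (2.2.1). So $\Theta$ is a covering of each open face, hence a bijection, and $\Theta$ is a homeomorphism of $K$.

We have $\bar\psi(x_j\circ\Theta)=\bar\psi(y_j)$. Indeed the two arguments are equal if $|x_j|\le\frac13$, and otherwise both lie on the same side of $[-b,b]$. So $N'$ is homeomorphic to the part over $K$ of
$$\{(x,a)\in\square^m\times\bar A:\ \bar\psi(x)=\bar\phi(a)\}.$$

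Third, this last space is $\bar A$ with an exterior collar $\{b\le\pm x_j\le1\}$ attached along each facet, and products of collars attached along the corners. The facets of $\bar A$ have compatible interior collars (Appendix A). Pushing the exterior collars into them gives a homeomorphism onto $\bar A$ that takes the part over each face $F$ to $\bar A_F$. The part over $K$ goes to $\bar\phi^{-1}(K)$, and $(z_0,o)$ goes to a vertex. \qed

\sect{Appendix A. Proof of Lemma 2.3.1.}

The argument takes place near the hypersurfaces, so it applies equally to the functions $s_j$ on $A$. We decrease $b$ freely.

Suppose $\p_1,\dots,\p_{k-1}$ have been found. The relevant $dy_l$ are independent, so a partition of unity gives a field $V$ on $\{|y_k|<b\}$ with $Vy_l=\delta_{kl}$ wherever $|y_l|<b$, for every $l$. For $j=1,\dots,k-1$ in turn we modify $V$ as follows. Where $|y_j|,|y_k|<b$, let $V'$ be the $\p_j$-invariant field that equals $V$ along $H_j$. Replace $V$ by
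$$\beta(y_j)V'+\big(1-\beta(y_j)\big)V,$$
where $\beta$ is supported in $(-b,b)$ and equals $1$ on $[-b/2,b/2]$. Then halve $b$.

The new field commutes with $\p_j$. The equations $Vy_l=\delta_{kl}$ persist, because $V'y_l$ is $\p_j$-invariant where $|y_l|<b$. For $l<j$, the bracket $[\p_l,V']$ is $\p_j$-invariant. It vanishes along $H_j$, where it equals $[\p_l,V]$ because the fields involved are tangent to $H_j$. Since also $\p_ly_j=0$, the new field still commutes with $\p_l$. At the end we put $\p_k=V$. \qed

\sect{Appendix B. Congruence Subgroups Preserve the Upper Sheet.}

Let $E=\mathbb{Q}(\sqrt5)$. The spinor norm is a homomorphism $SO(\cO)\to E^*/(E^*)^2$. It takes a product of reflections in vectors $v_1,\dots,v_{2l}$ to $\prod\langle v_i,v_i\rangle$ \cite[\S55]{OM}. Its value on $\gamma$ is $\det\frac12(1+\gamma)$ whenever this number is nonzero \cite{Z}.

The cocompact lattice $SO(\cO)$ is finitely generated, so the image of the spinor norm is finite. A nonsquare in $E$ remains a nonsquare at some finite prime \cite[\S65]{OM}. Choose such a prime for each nontrivial element of the image. If $q$ is sufficiently divisible and $\gamma\in\Gamma$, then $\det\frac12(1+\gamma)$ is so close to $1$ at each chosen prime that it is a square there. Hence $\gamma$ has trivial spinor norm.

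In particular, when $\gamma$ is written as a product of reflections, an even number of them are in timelike vectors. Those are exactly the reflections that exchange the two sheets. So $\gamma$ preserves $\HH^m$. \qed

\end{document}
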